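\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand\ff{{\mathbb F}}
\newcommand\cC{{\mathcal C}}
\newcommand\dgv{\delta_{\rm GV}}
\newcommand\dbz{\delta_{\rm BZ}}
\newcommand\rcrit{R_{\rm crit}}
\newcommand\rcut{R_{\rm cut}}
\newcommand\Esp{E_{\rm sp}}
\newcommand\Ebz{E_{\rm BZ}}
\newcommand\bfc{{\mathbf c}}
\newcommand\bfe{{\mathbf e}}
\newcommand\bfy{{\mathbf y}}
\newcommand\bfG{{\mathbf G}}
\newcommand\av{{\mathbb E}}
\renewcommand\epsilon{\varepsilon}

\begin{document}
\title{Multilevel expander codes beyond the Blokh--Zyablov bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct binary multilevel expander codes with linear-time decoding
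that correct more errors than half the Blokh--Zyablov distance at every
rate. The gain tends to a factor of two as the rate tends to one, and half
the Gilbert--Varshamov distance is reached up to rate $0.035$. The same
construction exceeds the Blokh--Zyablov exponent at every rate below
capacity. Both bounds are the exact limits of successive decoding unless the
Gilbert--Varshamov bound or the expurgated bound can be improved. A variant
attains, in linear time, an absolute constant fraction of the reliability
function of every binary symmetric channel.
\end{abstract}

\maketitle

\section{Introduction}
Tanner's codes on graphs \cite{tan81} were shown by Sipser and Spielman
\cite{sip96} to correct a constant fraction of errors in linear time.
Subsequent work \cite{zem01,bar02} brought their performance up to that of
concatenated codes. Barg and Z\'emor \cite{bar05} carried this programme
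over to the multilevel concatenations of Blokh and Zyablov \cite{blo82}.
Their decoder runs in linear time, corrects a fraction of errors approaching
$\dbz(R)/2$, and approaches the Blokh--Zyablov exponent $\Ebz(R,p)$.
The same radius \cite{gur05} and the same exponent \cite{wan08} are also
available with linear-time encoding. These are the best published
linear-time guarantees that we know of, except near rate one, where codes
on random expanders \cite{zya75,sip96} do better.

Slower decoders have gone further. Thommesen \cite{tho83,tho87} proved that
concatenations with independent random inner codes reach the
Gilbert--Varshamov (GV) bound and the random coding exponent. Guruswami and
Indyk \cite{gur04} combined this with list decoding to correct half the GV
distance in polynomial time at very low rates. The range was later extended
to $R\le0.02$, in time $N^{1+o(1)}$ for length $N$ \cite{hem17,kop19}.
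Guruswami and Rudra \cite{gur09} list decode multilevel concatenations up
to radius $\dbz(R)$ in polynomial time. Recently Silas \cite{sil26} showed
that LDPC codes can be list decoded up to capacity in time
$2^{O(N/\sqrt{\log N})}$.

Our aim is to improve both halves of the main theorem of \cite{bar05} while
keeping the decoding time linear in the worst case. We obtain a radius
$\rho_*(R)>\dbz(R)/2$ and an exponent $E_*(R,p)>\Ebz(R,p)$
(Theorem~\ref{thm:main}). At rate $1/2$, for instance, the fraction of
errors corrected grows from $0.020$ to $0.039$. The construction joins the
multilevel list decoding of \cite{gur09} to Thommesen's random inner codes,
in the spirit of \cite{gur04}. Each level must satisfy two requirements:
the transmitted word has to survive list decoding, and no competing
codeword may be too close. We show that it suffices to meet the stricter of
the two at each level separately. Unlike that of \cite{bar05}, our
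construction is randomized, and we do not claim linear-time encoding.

One would like to reach half the GV distance and the full random coding
exponent at all rates. We do so only at low rates, but two further results
bear on this goal. Proposition~\ref{prop:limit} shows that a successive
decoder cannot improve on $\rho_*$ or $E_*$ without producing codes better
than any now known. Theorem~\ref{thm:const} shows that the restriction to
linear time costs at most an absolute constant factor in the exponent,
whatever the rate and the channel. The loss of the Blokh--Zyablov exponent,
in contrast, is unbounded.

Sect.~\ref{sect:notation} fixes notation. The new bounds are defined and
compared with the old ones in Sect.~\ref{sect:bounds}. The codes and their
decoder are the subject of Sect.~\ref{sect:parallel}, and the two further
results are proved in Sect.~\ref{sect:limits}.

\section{Notation}\label{sect:notation}
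Logarithms are binary, $h$ is the binary entropy, $D(\cdot\|\cdot)$ is the
binary divergence, $y^+=\max(y,0)$, and $\dgv(R)=h^{-1}(1-R)$. The channel
BSC$(p)$, $0<p<1/2$, has capacity $\cC=1-h(p)$. We usually omit $p$ from
the notation for exponents. Put
\[
z=2\sqrt{p(1-p)},\quad \lambda=-\log z,\quad \delta_z=\frac z{1+z},\quad
\rho_0=\frac{\sqrt p}{\sqrt p+\sqrt{1-p}},
\]
and $R_x=1-h(\delta_z)$, $\rcrit=1-h(\rho_0)$, $\rcut=1-\log(1+z)$.

We use the following standard facts \cite{gal68}. The sphere-packing
exponent is $\Esp(R)=D(\dgv(R)\|p)$ for $R\le\cC$ and $0$ for $R>\cC$. It is
convex, and it bounds the exponent of any sequence of codes from above.
We have $R_x<\rcrit<\rcut$. The function
\begin{equation}\label{eq:er}
E_r(R)=\min_{0\le w\le1}\Big[D(w\|p)+\big(1-R-h(\min(w,\tfrac12))\big)^+\Big]
\end{equation}
equals $\rcut-R$ for $R\le\rcrit$ and $\Esp(R)$ for $R\ge\rcrit$, and
$E_r(R)\ge\rcut-R$ for all $R$. As in \cite{bar05}, $E_0(R)$ stands for
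$\lambda\dgv(R)$ if $R\le R_x$ and for $E_r(R)$ otherwise. This is the best
exponent known for binary codes with no restriction on complexity. It
satisfies $E_0\le\lambda\dgv$ everywhere, and $E_0<\Esp$ below $\rcrit$.

All codes are linear over $\ff_2$, and the rate of a code is its binary
dimension divided by its length in bits. Decoders are deterministic.
Time is counted on a random access machine with words of $O(\log N)$ bits,
and implied constants may depend on all parameters other than the length.

\section{Bounds for multilevel concatenations}\label{sect:bounds}

\subsection{The Blokh--Zyablov bounds}
For a continuous nonincreasing function $\Theta\ge0$ on $[0,1]$ and for
$\tau>0$, let
\[
R_\Theta(\tau)=\int_0^1\Big(1-\frac{\tau}{\Theta(x)}\Big)^+dx ,
\]
the integrand being $0$ where $\Theta=0$. The function $R_\Theta$ is
continuous, and strictly decreasing as long as it is positive. Here $x$ is
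the rate of an inner code and the integrand is the rate of the outer code
paired with it. The distance $\dbz(R)$ is the solution of
$R_\Theta(\tau)=R$ for $\Theta=\dgv$. The two guarantees of \cite{bar05},
$\dbz(R)/2$ and $\Ebz(R)$, are the solutions for $\Theta=\dgv/2$ and for
$\Theta=E_0$.

The GV bound has the same form. Let $T(x)=1-2^{x-1}$. Differentiation
verifies that
\begin{equation}\label{eq:intT}
\int_0^x\frac{dx'}{T(x')}=\log\frac{1-T(x)}{T(x)} .
\end{equation}
Taking $x=1+\log(1-\delta)$, so that $T(x)=\delta$, gives
\begin{equation}\label{eq:gv}
R_T(\delta)=1-h(\delta)\qquad(0<\delta\le1/2).
\end{equation}

\subsection{Improved bounds}
We treat two cases in parallel. In each of them we set
\[
\Theta=\min(L,\mu T),\qquad\text{where}\quad
(L,\mu)=\begin{cases}(\dgv,\ 1/2)&\text{for worst-case errors},\\
(\Esp,\ \lambda)&\text{for the BSC}.\end{cases}
\]

\begin{definition}
The solution of $R_\Theta(\tau)=R$ is denoted by $\rho_*(R)$ in the first
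case $(0<R<1)$ and by $E_*(R)$ in the second $(0<R<\cC)$.
\end{definition}

In both cases $L-\mu T$ is strictly convex, positive at $0$, zero at $1$,
and negative just to the left of $1$. It therefore has a unique zero
$x_0\in(0,1)$. We have $\Theta=\mu T$ on $[0,x_0]$ and $\Theta=L$ on
$[x_0,1]$. For worst-case errors, $x_0\approx0.289$ and
$T(x_0)\approx0.389$.

\begin{proposition}\label{prop:compare}
{\rm(i)} $\rho_*(R)>\dbz(R)/2$ for $0<R<1$, and $E_*(R)>\Ebz(R)$ for
$0<R<\cC$.

{\rm(ii)} If $R\le1-h(T(x_0))$, then $\rho_*(R)=\dgv(R)/2$ in the first
case and $E_*(R)=E_0(R)$ in the second. In the first case this range is
$R\le0.0358\ldots$

{\rm(iii)} $\rho_*(R)/\dbz(R)\to1$ as $R\to1$.
\end{proposition}
\begin{proof}
(i) The function $h(w)+\log(1-w)$ is strictly concave and vanishes at $0$
and $1/2$. Hence $T>\dgv$ on $(0,1)$. In the first case this gives
$\Theta>\dgv/2$ on $(0,1)$. In the second it gives $\Theta\ge E_0$, with
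strict inequality on $(0,\rcrit)$. Both claims follow.

(ii) For $\tau\ge\mu T(x_0)$ the integrand vanishes beyond $x_0$, so
$R_\Theta(\tau)=R_T(\tau/\mu)=1-h(\tau/\mu)$. The solution is thus
$\mu\dgv(R)$ in the stated range. For the BSC we have
$\Esp(\rcrit)=E_0(\rcrit)<\lambda T(\rcrit)$, so $x_0<\rcut$. Then
$T(x_0)>T(\rcut)=\delta_z$, and the range lies in $(0,R_x)$.

(iii) For $\tau\le\Theta(x_0)$ we have
$R_\Theta(\tau)=R_{\dgv}(\tau)-c_0\tau$, where
$c_0=\int_0^{x_0}(2/T-1/\dgv)\,dx\approx0.26$. With $\delta=\dbz(R)$ and
$R$ close to $1$, this gives
\[
R_\Theta((1-\epsilon)\delta)\ \ge\
R+\epsilon\delta\int_0^R\frac{dx}{\dgv(x)}-c_0\delta .
\]
The integral diverges as $R\to1$, so eventually
$\rho_*(R)\ge(1-\epsilon)\delta$. Also $\rho_*\le\dbz$, since
$\Theta\le\dgv$.
\end{proof}

Some numerical values follow.
\[
\begin{array}{l|ccccc}
R&0.1&0.3&0.5&0.7&0.9\\\hline
\dbz(R)/2\ \text{\cite{bar05}}&0.091&0.042&0.020&0.0081&0.0015\\
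\rho_*(R)&0.153&0.079&0.039&0.0159&0.0030\\
\dgv(R)/2&0.158&0.095&0.055&0.0266&0.0065
\end{array}
\]
We record one more inequality for later use.

\begin{lemma}\label{lem:er}
For the BSC, $E_r(R_\Theta(\tau))\ge\tau$ whenever
$0<\tau\le\lambda\delta_z$.
\end{lemma}
\begin{proof}
If $\tau\le\Esp(\rcrit)$, take $x\ge\rcrit$ with $\Esp(x)=E_r(x)=\tau$. The
integrand vanishes beyond $x$, so $R_\Theta(\tau)\le x$, and the claim
follows. Otherwise the integrand vanishes beyond $\rcrit$. On $[0,\rcut]$ we
have $\lambda T\ge\lambda\delta_z\ge\tau$, so by \eqref{eq:intT}
\[
R_\Theta(\tau)\le\int_0^{\rcut}\Big(1-\frac\tau{\lambda T(x)}\Big)dx
=\rcut-\tau .
\]
Now use $E_r(R)\ge\rcut-R$.
\end{proof}

\section{Parallel concatenations}\label{sect:parallel}

\subsection{Single-level constructions}
We need outer codes that can be decoded from lists of symbols in linear
time.

\begin{definition}
A code $B\subset\Sigma^n$ is \emph{$(a,\ell)$-recoverable} if there is an
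algorithm with the following property. Given sets
$S_1,\dots,S_n\subset\Sigma$ of size at most $\ell$, it outputs $O(1)$
words, among them every $\bfc\in B$ such that $c_v\notin S_v$ for at most
$an$ positions $v$. A code $B^+\supset B$ that contains all the outputs is
called an \emph{envelope} of $B$.
\end{definition}

Our starting point is the following result.

\begin{theorem}[{\cite[Lemma D.2]{lr26}}]\label{thm:base}
For every $\ell$ and $0<\zeta<1/4$ there exist $s$ and $\eta>0$ such that,
for all large $n$, some code in $(\ff_2^s)^n$ of rate at least $1-\zeta$ is
$(\eta,\ell)$-recoverable in time $n\log^{O(1)}n$.
\end{theorem}

We also use ordinary expander codes, in the following known form
\cite{zya75,sip96}.

\begin{lemma}\label{lem:ss}
There is an absolute constant $\kappa$ such that, for every $0<\tau<1/2$
and all large $n$, some binary code of length $n$ and rate at least
$1-\kappa h(\tau)$ corrects $\tau n$ errors in time $O(n)$.
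\end{lemma}
\begin{proof}
We may assume $\tau<1/4$. Let $\sigma=\lceil2\tau n\rceil+2$ and
$d=4\lceil\log(2e/\tau)\rceil$. Form $d$ groups of $32\sigma$ parity
checks, and join each bit to one random check in each group. A set of
$j\le\sigma$ bits has at most $3dj/4$ neighbors only if at least $dj/4$ of
its choices repeat earlier ones. The probability that some set of size $j$
does so is at most
\[
(en/j)^j\,2^{dj}\,(j/32\sigma)^{dj/4}\le(en\,2^{-d/4}/\sigma)^j\le4^{-j}.
\]
Hence some graph has no such set. Split its checks into pieces of degree at
most the average degree, rounded up. This at most doubles their number and
does not decrease any neighborhood. In a graph of bounded degree with this
expansion, the bit-flipping algorithm of \cite{sip96} corrects $\tau n$
errors in linear time. The number of checks is at most
$64d\sigma=O(h(\tau)n)$, with an absolute implied constant.
\end{proof}

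The next two lemmas remove the logarithmic factors from
Theorem~\ref{thm:base}. Decoding an interleaved code from a few of its rows
is an idea of \cite{gop11,hem17}, and shortening the blocks until a table
can be used is a standard device.

\begin{lemma}\label{lem:wide}
Let $D\subset(\ff_2^s)^n$ have rate at least $1-\zeta$ and be
$(\eta,\ell)$-recoverable in time $t(n)$. There is
$\eta'=\eta'(\eta,\zeta)>0$ such that, for large $n$ and every $M$, some
code $D_M\subset(\ff_2^{sM})^n$ of rate at least $1-2\zeta$ is
$(\eta',\ell)$-recoverable in time $O(Mn+t(n))$ and has an envelope of
distance greater than $\eta'n$. The implied constants, including the number
of outputs, do not depend on $M$.
\end{lemma}
\begin{proof}
Choose $\eta'\le\eta$ so that Lemma~\ref{lem:ss} gives a binary code $X$ of
rate at least $1-\zeta$ correcting $2\eta'n$ errors. View a word as an array
with $M$ rows over $\ff_2^s$, or equivalently with $sM$ binary rows; its
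symbols are the columns. The envelope consists of the arrays whose binary
rows lie in $X$. The code $D_M$ consists of those arrays in the envelope
whose $M$ rows lie in $D$.

For $\beta\in\ff_2^M$ and a column $y$, put $\beta(y)=\sum_j\beta_jy_j$.
Given $O(n)$ nonzero columns, we can find in time $O(Mn)$ a vector $\beta$
that is nonzero on at least half of them. Indeed, fix
$\beta_M,\dots,\beta_1$ in this order, keeping the partial sums. If the first
nonzero entry of $y$ is $y_j$, then $\beta(y)$ is determined once $\beta_j$
is fixed, and it vanishes for at most one value of $\beta_j$. Choose the
value that is good for at least half of these columns.

Apply this $k=\lceil\log(\ell^2/\eta')\rceil$ times to the differences of
those pairs within the sets $S_v$ that have not yet been separated. We get
$\beta^1,\dots,\beta^k$ which jointly distinguish the elements of $S_v$ for
all but $\eta'n$ positions $v$. Run the algorithm of $D$ on the sets
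$\beta^r(S_v)$, for $r=1,\dots,k$. For every $k$-tuple of outputs, one from
each run, form an array by taking in each $S_v$ an element with the
prescribed $k$ values, or zero if there is none. Decode its binary rows with
$X$, and keep the result if it lies in the envelope.

Suppose that $\bfc\in D_M$ misses at most $\eta'n$ of the sets $S_v$. By
linearity $\beta^r(\bfc)\in D$, so this word is found in the $r$th run. The
array formed from these $k$ words differs from $\bfc$ in at most $2\eta'n$
columns, and so it is decoded to $\bfc$.
\end{proof}

\begin{lemma}\label{lem:linear}
Theorem~\ref{thm:base} holds with time $O(n)$.
\end{lemma}
\begin{proof}
Let $I$ be a code of length $n'$ that is $(\eta_1,\ell)$-recoverable in time
$O(n')$ with at most $\ell'$ outputs. Apply Theorem~\ref{thm:base} with list
size $\ell'$ and length $n''$. Use Lemma~\ref{lem:wide} to widen its symbols
to the bit length of $I$, obtaining an $(\eta_2,\ell')$-recoverable code.
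Keep the words all of whose symbols lie in $I$, and regard them as words of
length $n'n''$ over the alphabet of $I$. The relative redundancy of the new
code is at most the sum of those of its two constituents. Running the
algorithm of $I$ on each symbol, and then that of the wide code, shows that
it is $(\eta_1\eta_2,\ell)$-recoverable in time
$O(n'n''+n''\log^{O(1)}n'')$.

Start with a code from Theorem~\ref{thm:base} of length
$n_1\sim\sqrt{\log n}$. Its algorithm has $2^{O(n_1)}=n^{o(1)}$ possible
inputs. We tabulate it in time $o(n)$, after which each call costs $O(n_1)$.
Apply the above step with $n''=n_2\sim2^{(\log\log n)^2}$, and once more
with $n''=\lfloor n/(n_1n_2)\rfloor$. Here $n_1$ and $n_2$ are rounded to
multiples of the constants required for widening. In both steps $n'$ exceeds
every fixed power of $\log n''$, so the time stays linear. Pad with $o(n)$
zeros, and use $\zeta/6$ in place of $\zeta$ throughout.
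\end{proof}

We pass to arbitrary rates by the graph construction of Alon, Edmonds and
Luby \cite{alo95}.

\begin{proposition}\label{prop:outer}
For every $\ell$ and small $\epsilon_0>0$ there are arbitrarily large $t$
with the following property. For each $0<a<1$ and all large $n$, some code
$B\subset(\ff_2^t)^n$ of rate at least $1-a-4\epsilon_0$ is
$(a,\ell)$-recoverable in time $O(n)$ and has an envelope of distance at
least $an+1$.
\end{proposition}
\begin{proof}
We may assume $a+4\epsilon_0<1$, since otherwise $B=\{0\}$ will do. Put
$k=\lceil6\ell/\epsilon_0\rceil$. Lemmas \ref{lem:linear} and \ref{lem:wide}
give $(\eta,2^k)$-recoverable codes $D_M$ of rate at least $1-\epsilon_0$,
with $\eta$ independent of $M$. Fix an even
$\Delta\ge36/(\epsilon_0^2\eta)$. Let $s\ge2\log(2\ell)/\epsilon_0$ be any
large integer such that $t=s\Delta$ is the symbol size of some $D_M$.

Define a local code $W\subset(\ff_2^s)^\Delta$ by
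$\lceil(a+2\epsilon_0)t\rceil$ random binary parity checks. Given $\Delta$
sets of size at most $\ell$, at most $(2\ell)^\Delta2^{(a+\epsilon_0)t}$
words miss no more than $(a+\epsilon_0)\Delta$ of them. The probability that
$W$ contains $k$ linearly independent such words is at most
$2^{-k\epsilon_0t/2}\le2^{-3\ell t}$, and there are at most $2^{2\ell t}$
choices of the sets. The same count with $k=1$ and all sets equal to $\{0\}$
bounds the distance. So we can fix $W$ with distance greater than
$(a+\epsilon_0)\Delta$ that is $(a+\epsilon_0,\ell)$-recoverable, by
exhaustive search, with at most $2^k$ outputs.

Take a $\Delta$-regular bipartite graph on $n+n$ vertices with second
singular value at most $3\sqrt\Delta$; such graphs exist for all large $n$
\cite{fri08}. Write an element of $\ff_2^s$ on each edge, so that each
vertex sees $t$ bits. Require that the word seen by each left vertex lie in
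$W$, and that these $n$ words form a codeword of $D_M$. The $n$ words seen
by the right vertices then form a codeword of $B$. The rate of $B$ is at
least $1-a-4\epsilon_0$. Replacing $D_M$ by its envelope defines $B^+$.

Let $S$ be a set of at most $(a+\epsilon_0/2)n$ right vertices. The
eigenvalue bound gives
$\sum_u(\deg_S(u)/\Delta-|S|/n)^2\le9n/\Delta$, where $u$ runs over the left
vertices. Hence at most $\eta n$ left vertices have more than
$(a+\epsilon_0)\Delta$ edges into $S$.

If $S$ is the support of a word of $B^+$, then at most $\eta n$ of its left
words are nonzero, so the word is zero. This proves the distance bound. To
decode, project the input sets onto the edges, run the algorithm of $W$ at
each left vertex, run that of $D_M$ on the resulting sets, and discard
outputs not in $B^+$. Taking for $S$ the positions at which a codeword
misses the input sets shows that this codeword is found.
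\end{proof}

\subsection{A multilevel construction}
Fix one of the two cases of Sect.~\ref{sect:bounds}, a number
$0<\tau<\Theta(0)$, the number of levels $m$, and $\epsilon_0>0$. Put
$\delta=\tau/\mu<1/2$ and $\ell=2^{2m}$. Let $t$ be as in
Proposition~\ref{prop:outer}. The code has $n$ blocks of $b=mt$ bits, so its
length is $N=nb$. For $1\le i<m$ let
\[
w_i=\dgv\Big(\frac{i+1}m\Big),\qquad a_i=\frac{\tau}{\Theta((i+1)/m)} .
\]
Level $i$ is \emph{active} if $a_i<1$. The active levels form an initial
segment $1,\dots,m'$.

\medskip\noindent{\sc Roster of component codes.}

1. For each active level, an $(a_i,\ell)$-recoverable outer code
$B_i\subset(\ff_2^t)^n$ with envelope $B_i^+$, given by
Proposition~\ref{prop:outer}.

2. For each block $v$, a binary $b\times b$ matrix $\bfG_v$ cut into
$t\times b$ layers $\bfG_{1,v},\dots,\bfG_{m,v}$. The first $i$ layers
generate the inner code $A_{i,v}$.
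\medskip

Call $\bfG_v$ \emph{good} if it is invertible and, for each $i<m$, every
ball of radius $w_ib$ contains at most $\ell$ words of $A_{i,v}$. A uniform
matrix is invertible with probability greater than $0.28$. If a ball
contains more than $\ell$ codewords, then $2m$ linearly independent messages
are mapped into it. As in \cite{zya81}, the probability of this event for a
given $i$ is at most $2^b(2^{it}2^{-(i+1)t})^{2m}=2^{-b}$. For large $t$,
a uniform matrix is therefore good with probability at least $1/4$. We choose
the $\bfG_v$ independently and uniformly among the good matrices. Then
\begin{equation}\label{eq:unif}
\Pr(f\bfG_v=y)\le4\cdot2^{-b}\qquad(f,y\in\ff_2^b,\ f\ne0).
\end{equation}

\begin{definition}
The code $C$ consists of the words $(c_1,\dots,c_n)$ with
$c_v=\sum_{i\le m'}f_{i,v}\bfG_{i,v}$, where
$(f_{i,1},\dots,f_{i,n})\in B_i$ for each $i$. Replacing every $B_i$ by
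$B_i^+$ defines a code $C^+\supset C$.
\end{definition}

\subsection{Parameters}
The integrand of $R_\Theta$ is nonincreasing and at most $1$. Hence
\begin{equation}\label{eq:rate}
R(C)\ge\frac1m\sum_{i\le m'}(1-a_i)-4\epsilon_0
\ge R_\Theta(\tau)-\frac2m-4\epsilon_0 .
\end{equation}
The \emph{support} of a word will mean the set of its nonzero blocks.

\begin{lemma}\label{lem:spectrum}
Let $S$ be a nonempty set of $un$ blocks. If $u\le2\delta$, no word of $C^+$
has support $S$. If $u>2\delta$, every word $\bfy$ with support $S$
satisfies
\[
\Pr(\bfy\in C^+)\le4^n\,2^{-uN(1-R_\Theta(\tau/u))}
\le4^n\,2^{-uNh(\delta/u)} .
\]
\end{lemma}
\begin{proof}
Since the $\bfG_v$ are invertible, the support of a codeword is the union of
the supports of its outer words. The distance of $B_i^+$ is at least
$a_in+1$, and $a_i\ge\tau/(\mu T(0))=2\delta$. This proves the first claim.

By the Singleton bound, at most $2^{tn(u-a_i)^+}$ words of $B_i^+$ are
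supported within $S$. By monotonicity,
\[
\frac1m\sum_{i\le m'}(u-a_i)^+\le
\int_0^1\Big(u-\frac\tau{\Theta(x)}\Big)^+dx=uR_\Theta(\tau/u).
\]
So at most $2^{uNR_\Theta(\tau/u)}$ tuples of outer words have support $S$.
By \eqref{eq:unif}, each is mapped to $\bfy$ with probability at most
$4^n2^{-uN}$. The last inequality follows from $\Theta\le\mu T$ and
\eqref{eq:gv}.
\end{proof}

\begin{proposition}\label{prop:dist}
Let $0<\delta'<\delta$. If $t$ is large enough, then with probability
$1-2^{-\Omega(N)}$ the distance of $C^+$ exceeds $\delta'N$.
\end{proposition}
\begin{proof}
Let $\sigma$ be the minimum of $u\,(h(\delta/u)-h(\delta'/u))$ over
$2\delta\le u\le1$; it is positive. Summing Lemma~\ref{lem:spectrum} over the
$2^n$ supports, the expected number of nonzero codewords of weight at most
$\delta'N$ is at most $8^n2^{-\sigma N}$. Take $b>6/\sigma$.
\end{proof}

\subsection{Decoding}\label{sect:decoding}
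Let $\bfy=\bfc+\bfe$ be received, with $\bfc\in C$. The decoder goes through
the levels $i=m',\dots,1$ and explores a tree. A branch entering stage $i$
holds one outer word for each of the levels above $i$. The stage has three
steps.

1. In each block $v$, subtract the contribution of these outer words from
$y_v$, and find all words of $A_{i,v}$ within distance $w_ib$ of the result.

2. Let $S_v$ be the set of level-$i$ message symbols of the words found.
Since $\bfG_v$ is good, $|S_v|\le\ell$.

3. Run the algorithm of $B_i$ on $S_1,\dots,S_n$, and open one branch for
each output.

Each leaf determines a word of $C^+$, called a \emph{candidate}. The decoder
returns a candidate closest to $\bfy$. The tree has $O(1)$ nodes and each
costs $O(N)$, so the total time is $O(N)$.

\begin{lemma}\label{lem:list}
Suppose that, for each active $i$, at most $a_in$ blocks contain more than
$w_ib$ errors. Then $\bfc$ is a candidate.
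\end{lemma}
\begin{proof}
Consider a branch that holds the transmitted outer words of the levels above
$i$. After the subtraction, block $v$ contains a word of $A_{i,v}$ plus
$e_v$. So $S_v$ contains the transmitted symbol whenever $e_v$ has weight at
most $w_ib$, and step~3 outputs the transmitted word of $B_i$. The claim
follows by induction.
\end{proof}

\subsection{Performance}
For the BSC it remains to bound the probability that a wrong candidate is
preferred to $\bfc$. Let $P^+$ be the probability that some nonzero
$\bfc'\in C^+$ satisfies $|\bfe+\bfc'|\le|\bfe|$, where $|\cdot|$ is the
Hamming weight.

\begin{proposition}\label{prop:ml}
In the case of the BSC, let $0<\delta'<\delta$ and let $t$ be large. With
probability $1-2^{-\Omega(N)}$ over the inner matrices,
$P^+\le(N+1)16^n\,2^{-\lambda\delta'N}$.
\end{proposition}
\begin{proof}
Let $P_S$ be the probability that there is such a word $\bfc'$ with support
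$S$ and weight greater than $\delta'N$. On the event of
Proposition~\ref{prop:dist} we have $P^+\le\sum_SP_S$. We bound the average
of $P_S$ over the inner matrices when $|S|=un$ and $u>2\delta$.

First let $\delta/u\le\delta_z$. The error restricted to $S$ has weight
$wuN$ with probability at most $2^{-uND(w\|p)}$. For such an error, at most
$2^{uNh(\min(w,1/2))}$ words $\bfc'$ supported on $S$ satisfy
$|\bfe+\bfc'|\le|\bfe|$. The probability that one of them lies in $C^+$ is
bounded by Lemma~\ref{lem:spectrum}, and also by $1$. Using \eqref{eq:er}
and then Lemma~\ref{lem:er},
\[
\av P_S\le(N+1)4^n\,2^{-uNE_r(R_\Theta(\tau/u))}\le(N+1)4^n\,2^{-\tau N}.
\]

Now let $\delta/u>\delta_z$. A fixed word of weight $j$ satisfies the
inequality with probability at most $z^j$. By Lemma~\ref{lem:spectrum},
\[
\av P_S\le4^n\sum_{\delta'N<j\le uN}
2^{\,uN(h(j/(uN))-h(\delta/u))-\lambda j}.
\]
For $j\le\delta N$ the exponent is at most $-\lambda\delta'N$. For
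$j\ge\delta N$ it is decreasing in $j$, because $h'(w)\le\lambda$ for
$w\ge\delta_z$, and so it is at most $-\lambda\delta N$.

Since $\tau=\lambda\delta$, both cases give
$\av P_S\le(N+1)4^n2^{-\lambda\delta'N}$. Sum over $S$ and apply Markov's
inequality with the factor $2^n$.
\end{proof}

We can now state the main result. As in \cite{bar05}, the rates of the
outer codes are chosen differently for the two claims.

\begin{theorem}\label{thm:main}
Let $\epsilon>0$. In each of the following cases there is a choice of
parameters such that, for all large $n$ and with probability
$1-2^{-\Omega(N)}$, the code $C$ has rate at least $R$ and the algorithm of
Sect.~\ref{sect:decoding} runs in time $O(N)$ with the stated guarantee.

{\rm(a)} For $0<R<1$, it corrects every pattern of at most
$(\rho_*(R)-\epsilon)N$ errors.

{\rm(b)} For $0<R<\cC$, its error probability on {\rm BSC}$(p)$ is at most
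$2^{-N(E_*(R,p)-\epsilon)}$.
\end{theorem}
\begin{proof}
Let $\tau_*$ be $\rho_*(R)$ or $E_*(R)$. We may assume $\epsilon<\tau_*$.
Put $\tau=\tau_*-\epsilon/2$ and $\delta'=(\tau-\epsilon/4)/\mu$. Then
$R_\Theta(\tau)>R$, so by \eqref{eq:rate} we can fix $m$ and $\epsilon_0$
with $R(C)\ge R$. After that we take $t$ large.

(a) If there are at most $\delta'N/2\le\tau N$ errors, then at most
$\tau n/w_i\le a_in$ blocks contain more than $w_ib$ of them. By
Lemma~\ref{lem:list}, $\bfc$ is a candidate. By Proposition~\ref{prop:dist}
it is strictly closer to $\bfy$ than any other word of $C^+$.

(b) For an active level, $w_i>p$. A block contains more than $w_ib$ errors
with probability at most $2^{-b\Esp((i+1)/m)}\le2^{-b\tau/a_i}$. The
hypothesis of Lemma~\ref{lem:list} therefore fails with probability at most
$m2^n2^{-\tau N}$. If it holds, the decoder can err only on the event
defining $P^+$. By Proposition~\ref{prop:ml} the total error probability is
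at most $2^{-N(\tau-\epsilon/4-5/b)}$ for large $n$. Take $b>20/\epsilon$.
\end{proof}

\section{How far linear-time decoding can go}\label{sect:limits}

\subsection{Successive decoding}
Let $C$ be any binary linear code whose coordinates are split into $n$
blocks of length $b$. For a set $S$ of blocks, let $C_S$ be the subcode
supported within $S$. Let $\Lambda(y)$ be the measure of
$\{x\in[0,1]:L(x)>y\}$; this is the inverse function of $L$, extended by
zero.

\begin{definition}
The code $C$ is \emph{$\tau$-successive} if every nonempty set $S$ contains a
block on which the projection of $C_S$ has dimension at most
$b\Lambda(\tau n/|S|)$.
\end{definition}

The definition models decoders that settle blocks one at a time, using all
linear consequences of the blocks already settled. Suppose that only $S$
remains. An adversary with $\tau N$ errors, or a channel event of exponent
$\tau$, can raise the noise throughout $S$ to a level whose capacity is
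$\Lambda(\tau n/|S|)$. To continue, the decoder needs a block whose local
code has rate no larger than this. Our codes are $\tau$-successive: a level
contributes to $C_S$ only if $a_i<|S|/n$, which forces
$i/m\le\Lambda(\tau n/|S|)$.

\begin{proposition}\label{prop:limit}
Let $0<\tau<\Theta(0)$ and $\epsilon>0$. Consider $\tau$-successive codes of
rate at least $R_\Theta(\tau)+\epsilon$, with $n\to\infty$.

{\rm(a)} If they correct $\tau N$ errors, then suitable shortenings of them
exceed the asymptotic GV bound.

{\rm(b)} If they have error exponent $\tau$ on {\rm BSC}$(p)$, then suitable
shortenings of them have exponent greater than $E_0$ at their rate.
\end{proposition}
\begin{proof}
Let $\delta=\tau/\mu$ and $u_0=\min(1,\tau/\Theta(x_0))$. By Fubini's
theorem, $R_\Theta(\tau)$ is the integral over $u\in(0,1]$ of the measure of
$\{x:\Theta(x)>\tau/u\}$. This set is $\{x:\mu T(x)>\tau/u\}$ for
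$u\le u_0$, and $\{x:L(x)>\tau/u\}$ for $u>u_0$. With \eqref{eq:gv} we get
\[
R_\Theta(\tau)=u_0\big(1-h(\delta/u_0)\big)+\int_{u_0}^1\Lambda(\tau/u)\,du .
\]
Start from the set of all blocks, and repeatedly remove the block provided
by the definition, until a set $S$ of $\lceil u_0n\rceil$ blocks remains.
Each removal lowers the dimension by at most the dimension of the
projection. The total loss is at most
$N\int_{u_0}^1\Lambda(\tau/u)\,du+O(b)$. Hence $C_S$, as a code of length
$(u_0+o(1))N$, has rate at least $1-h(\delta/u_0)+\epsilon-o(1)$.

In case (a), its relative distance is at least $\delta/u_0-o(1)$. In case
(b), revealing the transmitted blocks outside $S$ can only help a decoder,
so $C_S$ has exponent at least $\tau/u_0=\lambda\delta/u_0$. Since
$E_0\le\lambda\dgv$, this exceeds $E_0$ at its rate.
\end{proof}

Continuing the removals to the end shows, with no further hypothesis, that a
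$\tau$-successive code has rate at most $R_L(\tau)+o(1)$. In this model the
radius is thus at most $\dbz(R)$, which Theorem~\ref{thm:main} attains
asymptotically as $R\to1$.

\subsection{A fixed fraction of the reliability function}
Since $\Esp(x)\le\dgv(x)\log(1/p)$, we have $E_*(R)\le\dbz(R)\log(1/p)$.
On the other hand, $E_0(R)\sim\frac12\dgv(R)\log(1/p)$ as $p\to0$, and
$\dbz(R)/\dgv(R)\to0$ as $R\to1$. So both $\Ebz$ and $E_*$ can be an
arbitrarily small fraction of $E_0$. This loss can be removed by replacing
the innermost levels with an expander code that acts on single bits.

\begin{theorem}\label{thm:const}
There is an absolute constant $c>0$ such that, for every $0<p<1/2$ and
$0<R<\cC$, there are arbitrarily long codes of rate at least $R$ that are
decodable in time $O(N)$ with error probability at most
$2^{-cN\Esp(R,p)}$ on {\rm BSC}$(p)$.
\end{theorem}
\begin{proof}
Put $\delta=\dgv(R)$ and $\gamma=\delta-p$. Since $h(w)\le w\log(e/w)$,
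there is an absolute $c_1\in(0,1)$ with $\kappa h(c_1w)\le h(w)$ for all
$w\le1/2$. Let $M=(e/c_1)^2$.

If $\delta\ge Mp$, use the code of Lemma~\ref{lem:ss} with $\tau=c_1\delta$.
Its rate is at least $R$, and its exponent is at least
\[
D(\tau\|p)\ge\tau\log\frac\tau{ep}\ge\frac{c_1}2\,\delta\log\frac\delta p
\ge\frac{c_1}2\Esp(R).
\]

From now on let $\delta<Mp$. Fix an absolute $p_0\le1/625$ such that
$h'(Mp)\ge\frac12\log(1/p)$ for $p<p_0$. Put $w_*=25p$ if $p<p_0$, and
$w_*=1/2$ otherwise. Then $w_*\le Kp$ with $K=1/(2p_0)$. Let
$x_*=1-h(w_*)$ and $E=c_2\gamma^2/p$, where $c_2$ is a small absolute
constant. As $\Esp(R)\le3\gamma^2/p$, it is enough to reach the exponent
$E/2$.

\emph{Construction.} Use $m$ levels and independent uniform invertible
matrices $\bfG_v$, so that \eqref{eq:unif} still holds. Levels with
$i/m\le x_*$ are left uncoded. For the others put $a_i=2E/E_r(i/m)$. Let
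$B_i$ be the code of Proposition~\ref{prop:outer} with $\ell=1$ if $a_i<1$,
and $B_i=\{0\}$ otherwise. If $p<p_0$, intersect the resulting code with a
code $X$ from Lemma~\ref{lem:ss} that corrects $EN$ errors. If $p\ge p_0$,
then $x_*=0$, every level is coded, and $X$ is not needed.

\emph{Rate.} For $p<w\le w_*$, split the minimum in \eqref{eq:er} at the
midpoint of $p$ and $w$. Since $|h''|\ge1/w$ on $(0,w]$, both parts give
\[
E_r(1-h(w))\ge\frac{(w-p)^2}{8w}\ge\frac{(w-p)^2}{8Kp}.
\]
Let $\beta^2=16KpE$. Put $\varphi(w)=1$ for $w\le p$ and
$\varphi(w)=\min(1,\beta^2/(w-p)^2)$ for $w>p$. Up to $O(1/m+\epsilon_0)$,
the relative redundancy of the levels is at most
$\int_0^{w_*}\varphi(w)h'(w)\,dw$. Now $0\le\varphi\le1$,
$\int\varphi\le p+2\beta$, and $h'$ is nonnegative and decreasing on
$(0,1/2]$. For $c_2\le1/(256K)$ we have $2\beta\le\gamma/2$, so the integral
is at most $h(p+\gamma/2)$.

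If $p<p_0$, then $h(\delta)-h(p+\gamma/2)\ge(\gamma/4)\log(1/p)$. Writing
$y=\gamma/p\le M$, the relative redundancy of $X$ is at most
\[
\kappa h(E)\le\kappa\gamma\,c_2y\Big(\log\frac1p+\log\frac e{c_2y^2}\Big)
\le\frac\gamma8\log\frac1p ,
\]
provided that $c_2$ is small enough in terms of $\kappa$ and $M$. In both
cases the total is less than $h(\delta)=1-R$ for large $m$ and small
$\epsilon_0$.

\emph{Decoding.} Go through the nonzero coded levels in decreasing order. At
level $i$, decode each block to a nearest word of $A_{i,v}$, run the
algorithm of $B_i$ on the symbols obtained, and keep the closest output.
If the earlier stages were correct, this succeeds whenever fewer than
$a_in/2$ blocks are decoded wrongly. We count ties as errors. Over the noise
and the matrices the block errors are independent, and by \eqref{eq:unif}
and \eqref{eq:er} each has probability at most $4(b+1)2^{-bE_r(i/m)}$. So
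the stage fails with probability at most $(8(b+1))^n2^{-EN}$.

If $p<p_0$, we next decode each block to a nearest word of the inner code
spanned by the uncoded levels, whose rate is at most $1-h(25p)$. Let $Z_v$
be the number of wrong bits left in block $v$. It is $0$ if the block is
decoded correctly, and at most $2|e_v|$ otherwise. A ball of radius $j$
contains at most $(1+p)^bp^{-j}$ words. Put $\sigma=1/\log(1/p)$. Using
$\min(1,4q)\le4q^\sigma$, we find that given $e_v$ the block is decoded
wrongly with probability at most
$4\cdot2^{-b\sigma h(25p)}(1+p)^b2^{|e_v|}$. Since
$\av\,8^{|e_v|}=(1+7p)^b$,
\[
\av\,2^{Z_v}\le1+4\big[(1+p)(1+7p)\,2^{-\sigma h(25p)}\big]^b\le5 .
\]
The last step holds because $\log((1+p)(1+7p))\le12p$, whereas
$\sigma h(25p)\ge12.5p$ for $p\le1/625$. Hence $\sum_vZ_v>EN$ with
probability at most $5^n2^{-EN}$. Otherwise the decoder of $X$ removes the
remaining errors.

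All the steps take time $O(N)$. For large $b$ and $n$, the error probability
averaged over the matrices is at most $2^{-EN/2}$. The failure events do not
depend on the transmitted word, so some choice of the matrices attains this
bound.
\end{proof}

\end{document}
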